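\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fa}{{\mathfrak{a}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ad}{\operatorname{ad}}
\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
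\numberwithin{equation}{section}

\begin{document}

\title[Eigenspaces and generators]{Eigenspaces in Irreducible Linear Groups with Few Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an absolutely irreducible $d$-generator subgroup of $\GL(V)$, in any
characteristic, has an element all of whose eigenspaces have dimension at most
$\eps\dim V$, provided $\dim V$ is large in terms of $d$ and $\eps$. Guralnick and Malle
had predicted such a bound on fixed spaces for finite simple groups. The main step is an
analogue for permutation groups which strengthens the solution of the restricted
Burnside problem.
\end{abstract}

\maketitle

\section{Introduction}

Let $G\ne1$ be an irreducible subgroup of $\GL(V)$. Peter Neumann conjectured in 1966
that $\dim C_V(g)\le(1/3)\dim V$ for some $g\in G$. Following work of Guralnick and
Mar\'oti \cite{GMa} on the average dimension of fixed spaces, this was proved by Guralnick
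and Malle \cite{GM1}. Equality holds for $\SO_3$, and it is natural to ask when the
fraction $1/3$ can be replaced by one that tends to $0$ as $\dim V$ grows. This is
possible for simple compact Lie groups \cite[Thm.~6]{GLM}, and for finite quasi-simple
groups in characteristic $0$:

\begin{thm}[{\cite[Thm.~6.1]{GM1}}] \label{thm:gm}
For each $\eps>0$ there is an $n$ such that every finite quasi-simple group $G$ has an
element whose eigenspaces on any irreducible $\CC G$-module $V$ with $\dim V>n$ have
dimension at most $\eps\dim V$.
\end{thm}

In \cite{GM2} it is predicted that the resulting bound on fixed spaces for simple groups
persists over every algebraically closed field. On the other hand, nothing of the kind
holds for arbitrary groups. Direct powers of $\fA_4$ have irreducible modules of unbounded
dimension on which every element fixes at least $1/9$ of the space, and direct powers of
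$\fA_5$ give primitive examples with $1/50$ \cite[Examples~6.4, 6.5]{GM1}.

These groups need many generators. Our main result is that there is no other obstruction.
It makes no assumption on the structure of the group or on the characteristic.

\begin{thm} \label{thm:main}
For all $d\ge1$ and $\eps>0$ there is an integer $n(d,\eps)$ with the following property.
Let $V$ be a vector space of finite dimension greater than $n(d,\eps)$ over an algebraically
closed field, and let $G\le\GL(V)$ be an irreducible group generated by $d$ elements.
Then there exists $g\in G$ all of whose eigenspaces have dimension at most $\eps\dim V$.
\end{thm}

Finite simple groups are $2$-generated, so the prediction in \cite{GM2} is a special case.
As far as we know, the theorem is new even for complex representations of finite
$p$-groups. In characteristic $0$ it can be stated in terms of characteristic
polynomials, as in the question of Calegari considered in \cite{GM2}:

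\begin{cor} \label{cor:char0}
Let $G\le\GL(V)$ be irreducible over an algebraically closed field of characteristic $0$.
Assume that the group of components of its Zariski closure is generated by $d$ elements
and that $\dim V>n(d+2,\eps)$. Then $G$ has a semisimple element whose characteristic
polynomial has no root of multiplicity greater than $\eps\dim V$.
\end{cor}

The principal difficulty lies with imprimitive groups. For them we need the following
result on permutation groups.

\begin{thm} \label{thm:perm}
Let $G$ be a transitive permutation group of finite degree $n$, generated by $d$ elements,
and let $\eps>0$. If $n$ is large in terms of $d$ and $\eps$, then some element of $G$ has
at most $\eps n$ cycles (fixed points included).
\end{thm}

For regular groups, this says that a large finite $d$-generator group has an element of
large order. That is the solution of the restricted Burnside problem, due to Zelmanov
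\cite{Z1} by way of the reduction of Hall and Higman \cite{HH}. We use their theorem, but
it does not suffice: a permutation may have many short cycles and still have enormous order,
so a counterexample to Theorem~\ref{thm:perm} is not known in advance to satisfy any
law of bounded length. The source of the additional information is:

\begin{thm} \label{thm:prop}
Let $P$ be a finitely generated pro-$p$ group and $H$ a closed subgroup. If almost every
element of $P$, with respect to Haar measure, has a positive power in $H$, then $H$ is open.
\end{thm}

Here $H$ need not be normal. Even for $H=1$ this goes beyond Zelmanov's theorem \cite{Z2}
that a finitely generated pro-$p$ group is finite if \emph{all} its elements have finite
order.

In Section~\ref{sec:prop} we prove Theorem~\ref{thm:prop} by Lie methods.
Section~\ref{sec:profinite} treats transitive actions of profinite groups, and
Theorem~\ref{thm:perm} is deduced in Section~\ref{sec:perm}. Quasi-simple linear groups are
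considered in Section~\ref{sec:simple}. The proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:char0} are completed in Section~\ref{sec:linear}, and we end with some
examples. Except for Theorem~\ref{thm:prop}, our results use the classification of finite
simple groups. The proof gives no explicit value for $n(d,\eps)$.

Generation of profinite groups is meant topologically. Compact groups, their open cosets
and their homogeneous spaces carry the natural probability measures. We write $\Fix(g)$ for
the set of fixed points of a permutation $g$, $\fix(g)$ for its measure, and
$\supp(g)=1-\fix(g)$.

\section{Pro-$p$ Groups} \label{sec:prop}

We will apply the following theorem of Zelmanov.

\begin{thm}[{\cite[Thm.~1.1]{Z3}}] \label{thm:zel}
A Lie algebra over a field is nilpotent if it satisfies a polynomial identity and is
generated by a finite set such that every commutator in the generators (including the
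generators themselves) is ad-nilpotent.
\end{thm}

Wilson and Zelmanov \cite{WZ} obtained Lie identities by linearizing a law that holds on
cosets, and Mann and Mart\'\i nez \cite{MM} considered power laws that hold with high
probability. We linearize in a similar way. The new problem is that our relations hold
only modulo a subalgebra, and we must bring them into an ideal.

Let $P$ and $H$ be as in Theorem~\ref{thm:prop} and put $\Omega=P/H$. Let $\fa$ be the
augmentation ideal of $\FF_p[[P]]$. The subgroups $P_n=P\cap(1+\fa^n)$ are open and normal
with trivial intersection. The map $g\mapsto g-1$ identifies $L=\bigoplus L_n$,
$L_n=P_n/P_{n+1}$, with the restricted Lie subalgebra of $\bigoplus\fa^n/\fa^{n+1}$
generated by $L_1$; see \cite[Ch.~11, 12]{DDMS}. Let $M$ be the restricted subalgebra
$\bigoplus(H\cap P_n)P_{n+1}/P_{n+1}$. Then $H$ is open if and only if $M$ has finite
codimension. Conjugation by $P$ is trivial on $L$. Hence:
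\begin{equation} \label{eq:fixed}
\text{if $w\in P_n$ fixes a point of $\Omega$, then its class in $L_n$ lies in $M$.}
\end{equation}

For a power $m$ of $p$ and $x,u_1,\dots,u_j\in L$, let $s_j(x;u)$ be the coefficient of
$t_1\cdots t_j$ in $(x+t_1u_1+\dots+t_ju_j)^m$, where the $t_i$ are central indeterminates.
Thus $s_0=x^m$, $s_m$ does not involve $x$, and $s_j=0$ for $j>m$. By the Leibniz rule,
\begin{equation} \label{eq:leibniz}
[s_j(x;u),v]=s_{j+1}(x;u,[x,v])+\sum_{i=1}^j s_j(x;u_1,\dots,[u_i,v],\dots,u_j).
\end{equation}

\begin{lem} \label{lem:linearize}
Let $x\in L_a$. There are a power $m>1$ of $p$ and an integer $D>a$ such that $s_j(x;u)$ and
$[s_j(x;u),y]$ lie in $M$ for all $j\ge0$, all $y\in L$ and all $u_i\in\bigoplus_{n\ge D}L_n$.
\end{lem}

\begin{proof}
Let $C$ be the coset of $P_{a+1}$ corresponding to $x$, and
$$X=\{(g,\omega)\in C\times\Omega\mid g^m\omega=\omega\}.$$
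As $C$ is invariant under conjugation, the measure of $X$ is the probability that
$g^m\in H$ for $g\in C$. So we can choose $m$ such that this measure exceeds $3/4$. Since
$X$ is closed, it is the intersection of the sets
$X_D=\{(gh,\omega)\mid(g,\omega)\in X,\ h\in P_D\}$. Choose $D>a$ such that
$X_D\setminus X$ has measure less than $2^{-m-2}$.

We may assume that $j\le m$ and that $y$ and the $u_i$ are homogeneous. Let $h_i\in P_D$
represent $u_i$, and for $S\subseteq\{1,\dots,j\}$ let $h_S$ be the product of the $h_i$,
$i\in S$, in increasing order. The set of $(g,\omega)$ with $(gh_S,\omega)\in X$ for all $S$
has measure greater than $1/2$. Thus for some $g\in C$ the elements $t_S=(gh_S)^m$ fix
pointwise a common set of measure greater than $1/2$. If $w$ is any word in the $t_S$ and
$z\in P$, then $w$ and $w^z$ have a common fixed point, so $[w,z]$ has a fixed point. By
\eqref{eq:fixed} it remains to find such a word $w$ that represents $s_j(x;u)$.

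Regard $g,h_1,\dots,h_j$ for the moment as free generators, and let $\pi_i$ be the
endomorphism that kills $h_i$ and fixes the other generators. Put $w_0=t_{\{1,\dots,j\}}$,
$w_i=w_{i-1}\pi_i(w_{i-1})^{-1}$ and $w=w_j$. Then $\pi_i(w)=1$ for all $i$, and $w$ is a
product in which each $t_S$ occurs once, with exponent $(-1)^{j-|S|}$. Expand $w-1$ as a
power series over $\FF_p$ in $\xi=g-1$ and $\eta_i=h_i-1$. Every monomial that occurs involves all
the $\eta_i$. Since $t_S=1+(gh_S-1)^m$, none has length less than $m$, and the part of
length $m$ is
$$\sum_S(-1)^{j-|S|}\Big(\xi+\sum_{i\in S}\eta_i\Big)^m,$$
the sum of all words of length $m$ that involve every $\eta_i$. Now give $\xi$ weight $a$
and $\eta_i$ weight $\deg u_i>a$. The terms of least weight are the words of length $m$ in
which each $\eta_i$ occurs exactly once. So $w$ represents $s_j(x;u)$.
\end{proof}

Let $I$ be the largest ideal of $L$ contained in $M$. The proof of the next lemma uses the
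standard filtration attached to a subalgebra in the theory of transitive Lie algebras.

\begin{lem} \label{lem:ideal}
The Lie algebra $L/I$ satisfies a polynomial identity, and each homogeneous $x\in L$ acts
nilpotently on it.
\end{lem}

\begin{proof}
Given $x$, take $m$ and $D$ from Lemma~\ref{lem:linearize} and put
$J=\bigoplus_{n\ge D}L_n$. By \eqref{eq:leibniz} the values of $s_m$ on $J$ span an ideal
of $L$, so they lie in $I$. As $m$ is a power of $p$, the multilinear part $s_m$ of
$(u_1+\dots+u_m)^m$ is a nonzero Lie polynomial. Replacing its variables by commutators of
length $D$ in disjoint sets of variables gives a nontrivial identity of $L/I$.

Let $C_0$ be the largest subspace of $M$ invariant under $\ad J$. It is a Lie subalgebra.
Put $C_{-1}=L$ and $C_{i+1}=\{c\in C_i\mid[c,L]\subseteq C_i\}$ for $i\ge0$. Induction on
$i$ and the Jacobi identity show first that $[C_i,C_0]\subseteq C_i$ and then that
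$[C_i,C_1]\subseteq C_{i+1}$, for all $i\ge-1$.

Let $y_1,\dots,y_b$ be a basis of $L$ modulo $J$, and $e=b(p-1)$. By the restricted
Poincar\'e--Birkhoff--Witt theorem, the associative algebra generated by $\ad L$ is spanned
by the operators
$$(\ad v_1)\cdots(\ad v_k)(\ad y_1)^{e_1}\cdots(\ad y_b)^{e_b},\qquad v_i\in J,\quad 0\le e_i<p.$$
All of these map $C_e$ into $C_0$. Hence $C_e\subseteq I$.

Let $Z$ be the span of all $s_j(x;u)$ with $j\ge0$ and $u_i\in J$. It is invariant under $\ad J$ by
\eqref{eq:leibniz}, and then so is $Z+[Z,L]$. The latter space lies in $M$ by
Lemma~\ref{lem:linearize}, hence in $C_0$. In particular $x^m\in C_1$. It follows that
$$(\ad x)^{m(e+1)}L=(\ad x^m)^{e+1}L\subseteq C_e\subseteq I.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prop}]
Let $L^\circ$ be the Lie subalgebra generated by $L_1$, and choose a homogeneous basis of it.
By Lemma~\ref{lem:ideal} and Theorem~\ref{thm:zel}, the image of $L^\circ$ in $L/I$ is
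nilpotent. So all but finitely many basis elements lie in $M$. Each of the others has a
$p^k$th power in $M$, for some $k$, by Lemma~\ref{lem:linearize}. Now $L$ is spanned by the
$p^k$th powers of the basis elements, and $M$ is closed under taking $p$th powers. Thus $M$ has
finite codimension.
\end{proof}

We write $\gamma_\infty(K)$ for the smallest closed normal subgroup of a profinite group
$K$ with pronilpotent quotient.

\begin{cor} \label{cor:pronil}
Let $K$ be a finitely generated profinite group and $H\ge\gamma_\infty(K)$ a closed subgroup
containing a positive power of almost every element. Then $H$ is open.
\end{cor}

\begin{proof}
We may assume that $K=\prod K_p$ and $H=\prod H_p$ are the products of their Sylow
subgroups. Each $H_p$ is open in $K_p$ by Theorem~\ref{thm:prop}. If $H_p\ne K_p$ for
infinitely many $p$, then $H$ is in the kernel of a map onto a product of cyclic groups of
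infinitely many different prime orders. But almost every element of such a product has
infinite order.
\end{proof}

\section{Profinite Groups} \label{sec:profinite}

Our goal in this section is:

\begin{thm} \label{thm:profinite}
Let $K$ be a finitely generated profinite group and $H$ a closed subgroup of infinite
index. For all $m\ge1$ and $\eps>0$ there exists $g\in K$ with $\fix(g^m)<\eps$ on $K/H$.
\end{thm}

We start with a lemma on finite groups.

\begin{lem} \label{lem:layer}
Let $G$ be a finite permutation group and $N$ a normal subgroup without fixed points, which
is a direct power of a simple group $T$, possibly abelian. Let $m\ge1$ and $\eps>0$.
\begin{enumerate}[\rm(a)]
\item If $|T|$ is large in terms of $m$ and $\eps$, then $\fix(g^m)<\eps$ for some $g\in N$.
\item If $N$ is transitive, then $\supp(y)\ge1/(4|T|)$ for all $1\ne y\in G$.
\item If $N$ is transitive and $\fix(y)\ge\eps$, then the order of $y\in G$ is bounded in
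terms of $|T|$ and $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $T$ has prime order $r>m$, then the mean of $\fix(g)=\fix(g^m)$ over $N$ is at most
$1/r$. Let $T$ be nonabelian and $\delta=\eps/(3m)$. By Jordan's theorem all nontrivial
irreducible $\CC T$-modules have large dimension. So Theorem~\ref{thm:gm} gives $x\in T$
such that $g=(x,\dots,x)$ fixes at most a fraction $\delta$ of each nontrivial irreducible
$\CC N$-module. All $N$-orbits have length at least $1/\delta$. Decomposing the permutation
module, we see that the number of cycles of $g$ is at most $2\delta$ times the degree. Hence
$\fix(g^m)\le2m\delta<\eps$.

For (b) and (c), note that $C_G(N)$ is semiregular and that no nontrivial normal subgroup
of $N$ has a fixed point. Suppose $T$ is abelian and $y$ has a fixed point. Then $N$ is
regular and $\fix(y)=|N:C_N(y)|^{-1}$, which gives (b). In (c), a bounded power of $y$
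centralizes $N/C_N(y)$, and the $|T|$th power of that element centralizes $N$. So assume that
$T$ is nonabelian.

(b) We may assume that $[y,n]\ne1$ for some $n\in N$. Then $z=[[y,n],t]\ne1$ for some $t$
in a simple factor $S$ of $N$. We have $z\in S$ and $\supp(z)\le4\supp(y)$, and $S$ is
generated by at most $|T|$ conjugates of $z$. So $1\le4|T|\supp(y)$.

(c) It is enough to bound the number of simple factors of $N$ moved by $y$. For this it is
enough to bound $k$, where $A$ is a product of $k$ factors with $A\cap yAy^{-1}=1$. There is a
point $\omega\in\Fix(y)$ such that $y$ fixes $a\omega$ for a proportion at least $\eps$ of the
elements $a\in A$. For these, $a^{-1}\cdot yay^{-1}$ fixes $\omega$. Identify
$A\times yAy^{-1}$ with $(T\times T)^k$, and let $D$ be the stabilizer of $\omega$ in this
group. Then $((a_i^{-1},a_i))_i\in D$ with probability at least $\eps$. Let $D_i$ be the
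projection to the $i$th copy of $T\times T$ of the subgroup of $D$ that is trivial in the
earlier copies. Given $a_1,\dots,a_{i-1}$, our event confines $(a_i^{-1},a_i)$ to one coset
of $D_i$. The pairs $(t^{-1},t)$ include the identity and generate $T\times T$. So
$\eps\le(1-1/|T|)^h$, where $h$ is the number of $i$ with $D_i\ne T\times T$. Thus the index
of $D$, which is at most $|T|^{2h}$, is bounded. As $D$ contains no simple factor of $N$, its
core is trivial, and $k$ is bounded.
\end{proof}

From now on $K$ is a finitely generated profinite group, $H$ is a closed subgroup, and $\mu$
is the invariant measure on $\Omega=K/H$.

\begin{defn}
We call $H$ \emph{nearly periodic} if for every $\eta>0$ there is an $m\ge1$ such that
$\supp(g^m)\le\eta$ on $\Omega$ for all $g\in K$. A chief factor $N/N'$ of $K$, with $N'$
open, is \emph{visible} if $N\not\le HN'$.
\end{defn}

If $H$ is nearly periodic, then so are its closed overgroups, and $H$ is nearly periodic in
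each open subgroup containing it. Moreover almost every element has a positive power in
$H$, since the probability that $g^m\in H$ is the mean of $\fix(g^m)$.

\begin{lem} \label{lem:zeroone}
Suppose there are $m_0\ge1$ and $\eps>0$ with $\fix(g^{m_0})\ge\eps$ for all $g\in K$. Then
$H$ is nearly periodic.
\end{lem}

\begin{proof}
Put $s=\sup_m\inf_g\fix(g^m)>0$. If the claim fails for some $\eta$, then for every $m$ each
open normal subgroup contains an element $y$ with $\supp(y^m)>\eta$. Let $\delta>0$ be small.
Choose $m$ with $\fix(g^m)>s-\delta$ for all $g$, and then $g_0$ with
$\fix(g_0^{m^2})<s+\delta$. Put $g=g_0^m$ and $B=\Fix(g)$. Then $\mu(B)>s-\delta$ and
$\fix(g^m)<s+\delta$. For a sufficiently small open normal subgroup $U$, the set
$B'=\{\omega\mid g^m\omega\in U\omega\}$ satisfies $\mu(B')<s+\delta$, and
$\mu(UB\setminus B)<\delta/m$.

Take $y\in U$ with $\supp(y^m)>\eta$. Replacing $y$ by a conjugate, we may assume that $y^m$
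moves a subset of $B$ of measure at least $\eta\mu(B)$. For $\omega\in B$ outside a set of
measure $\delta$, the points $y\omega,\dots,y^m\omega$ all lie in $B$, and then
$(gy)^m\omega=y^m\omega$. Both $B$ and $\Fix((gy)^m)$ are contained in $B'$. Therefore
$$s-\delta<\fix((gy)^m)\le s+2\delta-\eta(s-\delta),$$
which is false for small $\delta$.
\end{proof}

A closed subgroup of $K$ will be called \emph{subnormal} if its image in every finite
continuous quotient is subnormal.

\begin{lem} \label{lem:periodic}
Let $H$ be nearly periodic.
\begin{enumerate}[\rm(a)]
\item The composition factors of the visible chief factors have bounded order.
\item If $H\le N\trianglelefteq U$ with $U$ open and $N$ closed, then $N$ is open.
\item $H$ contains a nearly periodic subnormal subgroup $R$ of $K$.
\item If $H$ has infinite index, it lies in a subgroup that is maximal among the closed
subgroups of infinite index.
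\end{enumerate}
\end{lem}

\begin{proof}
(a) A visible factor $N/N'$ acts faithfully and without fixed points on $K/HN'$. Apply
Lemma~\ref{lem:layer}(a).

(b) Choose $m$ with $\supp(g^m)<1/|K:U|$ for all $g$. If $g\in U$, then $g^m$ fixes a point of
$U/H$, so $g^m\in N$. Thus $U/N$ is a finitely generated profinite group of finite exponent.
It is finite by the solution of the restricted Burnside problem.

(c) Choose a chief series $K=N_0>N_1>\cdots$ of open normal subgroups with trivial
intersection. The sets $K/HN_i$ are the levels of a rooted tree with boundary $\Omega$. The
stabilizer of a vertex of level $i$ acts on its children, and a quotient of $N_i/N_{i+1}$ is a
transitive normal subgroup of the induced group. By (a) and Lemma~\ref{lem:layer}(b), there is
$c>0$ such that an element which fixes a vertex and moves one of its children moves a
proportion at least $c$ of them.

Let $v_0,v_1,\dots$ be the ray given by the trivial cosets. Put $R_0=K$, let $R_{i+1}$ be the
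kernel of $R_i$ on the children of $v_i$, and put $R=\bigcap R_i$. Then $R\le H$ is
subnormal. An element $y$ moves the coset $kR$ exactly when it fixes some $kv_i$ and moves a
child of this vertex. Consider the vertices that are fixed by $y$, have a child moved by $y$,
and have no proper ancestor of this kind. They define disjoint subsets of $\Omega$, and $y$
moves a proportion at least $c$ of each. So the support of $y$ on $K/R$ has measure at most
$1/c$ times that on $\Omega$, and $R$ is nearly periodic.

(d) Let $U\ge H$ be open and let $S\ge H$ be a maximal open subgroup of $U$. A minimal normal
subgroup of the primitive group induced on $U/S$ is transitive, and is a visible chief factor
of $U$. By (a), applied to $U$, and Lemma~\ref{lem:layer}(b), the nontrivial elements of this
group have support bounded below independently of $S$. So its exponent is bounded, and hence so is
its order. It follows that there are only finitely many such $S$. Consequently a chain of proper
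closed subgroups of $U$ containing $H$ lies in a single $S$, and its union is not dense in $U$.
Now Zorn's lemma applies.
\end{proof}

We use the following well-known facts about a subnormal subgroup $R$ of a finite group $G$,
mostly due to Wielandt (see \cite{LS}). A component of $G$ lies in $R$ or centralizes $R$. For
each prime $r$, $O_r(G)$ normalizes $O^r(R)$. If $R$ is nilpotent, then $R\le F(G)$. If
$N\trianglelefteq G$, then $\gamma_\infty(RN)=\gamma_\infty(R)\gamma_\infty(N)$. Finally, an
irreducible $G$-module is completely reducible for $R$, by Clifford's theorem.

The next result takes the place of the Hall--Higman reduction. The use of a Sylow subgroup and
of the operator $1+g+\dots+g^{\ell-1}$ goes back to \cite{HH} and to Wilson's work on compact
torsion groups \cite{Wi}.

\begin{prop} \label{prop:visible}
Let $H$ be nearly periodic and maximal among the closed subgroups of infinite index. Then $K$
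has an open normal subgroup $U$ such that every visible chief factor $N/N'$ with $N\le U$ is
abelian and is centralized by $\gamma_\infty(\gamma_\infty(U))$.
\end{prop}

\begin{proof}
Suppose not. Take a descending sequence of open normal subgroups $U_i$ with trivial
intersection, and for each $i$ a visible chief factor $M_i=N_i/N_i'$ with $N_i\le U_i$ which
violates the conclusion for $U_i$. By Lemma~\ref{lem:periodic}(a) we may assume that all $M_i$
are powers of one simple group $T$. Let $p$ be a prime dividing $|T|$, and $P$ a Sylow
$p$-subgroup of $K$.

We define an open normal subgroup $Q_i\le U_i$ of $K$ and a finite quotient $F_i$ of $Q_i$ on
which $K$ acts. If $T$ is nonabelian, let $Q_i=N_i$ and $F_i=M_i$. If $T$ is abelian, let $F_i$
be the generalized Fitting subgroup of $U_i/C_{U_i}(M_i)$ and $Q_i$ its preimage in $U_i$.

\smallskip
\emph{Step 1: a stable cycle.}
The group $P$ acts nontrivially on $\Omega$, since the $M_i$ are visible. So for some power
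$\ell>1$ of $p$, the pairs $(g,\omega)\in P\times\Omega$ such that $\omega$ lies in a $g$-cycle
of length exactly $\ell$ form a set of positive measure. Let $X$ be the closed set of pairs with
$g^\ell\omega=\omega$, and let $\delta_i$ be the measure of
$$\{(gn,q\omega)\mid(g,\omega)\in X,\ n\in P\cap U_i,\ q\in U_i\}\setminus X.$$
Then $\delta_i\to0$. For fixed $n\in P\cap U_i$ and $q\in U_i$, the pairs $(g,\omega)\in X$ with
$(gn,q\omega)\notin X$ have measure at most $\delta_i$. Pass to a subsequence with
$\sum\delta_i<\infty$. By Fubini's theorem, for almost all $(g,\omega)\in X$,
\begin{equation} \label{eq:stable}
\operatorname{Prob}\big((gn)^\ell\text{ fixes }q\omega\big)\longrightarrow1\qquad(i\to\infty),
\end{equation}
where $n\in P\cap N_i$ and $q\in Q_i$ are random. Fix such a pair with cycle length exactly
$\ell$. After conjugating $H$ we may assume that $H$ is the stabilizer of $\omega$. Thus
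$y=g^{\ell/p}\notin H$. Choose $R\le H$ as in Lemma~\ref{lem:periodic}(c).

For large $i$ we will construct a subset $\Sigma_i$ of a finite $K$-set, and a normal subgroup
$F_i^0$ of $F_i$ invariant under the stabilizer of $\Sigma_i$, such that
\begin{enumerate}[\rm(i)]
\item $H$ and $y$ stabilize $\Sigma_i$;
\item the $K$-conjugates of $F_i^0$ intersect trivially;
\item $R$ induces a nilpotent group of automorphisms on $F_i/F_i^0$.
\end{enumerate}
In the next two steps we omit the index $i$ and write $\bar\omega$ for the image of $\omega$ in
$K/HN'$.

\smallskip
\emph{Step 2: $T$ is nonabelian.}
Let $\Sigma$ be the set of simple factors of $M$ that act nontrivially on $\Delta=M\bar\omega$,
and let $F^0$ be the product of the other factors, which is the kernel of $M$ on $\Delta$. Then
$\Sigma$ is nonempty and $H$-invariant, and (ii) holds. No member of $\Sigma$ fixes $\bar\omega$,
so none lies in the image of $R$ in $K/N'$. Hence $R$ centralizes all of them, giving (iii).

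Suppose that $y$ does not normalize some $S\in\Sigma$. As $g$ is a $p$-element, the conjugates
$g^jSg^{-j}$, $0\le j<\ell$, are distinct. Choose $1\ne s\in S$ in the image of $P\cap N$. By
\eqref{eq:stable}, for large $i$ the image of the coset $g(P\cap N)$ in $K/N'$ contains an element $x$
such that each of $x^\ell$ and $(sx)^\ell$ fixes more than a proportion $1-1/(8|T|)$ of $\Delta$.
But
$$(sx)^\ell x^{-\ell}=s\cdot xsx^{-1}\cdots x^{\ell-1}sx^{1-\ell}$$
is an element of $M$ with $S$-component $s$, so it is nontrivial on $\Delta$. This contradicts
Lemma~\ref{lem:layer}(b), and (i) follows.

\smallskip
\emph{Step 3: $T$ is abelian.}
Write $M$ additively. Let $M_0<M$ be the stabilizer of $\bar\omega$ and $\Lambda\ne0$ its
annihilator in the dual module $M^*$. Let $\Sigma$ be the set of those homogeneous components of
$M^*$, as an $\FF_pF$-module, to which $\Lambda$ projects nontrivially. Let $F^0$ be the kernel of
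$F$ on their sum. Then $H$ stabilizes $\Sigma$, and (ii) holds because $M^*$ is irreducible for $K$.

A normal subgroup of $F$ that fixes $\Lambda$ pointwise lies in $F^0$, since its fixed space is a
sum of homogeneous components. As $M$ is completely reducible for $R$, we have
$[M,R]=[M,R,\dots,R]$, and by subnormality this lies in $M_0$. So $R$ fixes $\Lambda$ pointwise.
Let $\bar R$ be the image of $R$ in $\GL(M)$. Each component of $F$ either is centralized by $\bar R$ or
lies in $\bar R$, and so in $F^0$. For each prime $r$, the group $[O_r(F),O^r(\bar R)]$ is normal in
$F$ and contained in $\bar R$, so it also lies in $F^0$. Thus $R$ acts trivially on the images of the
components in $F/F^0$, and as an $r$-group on the image of $O_r(F)$. This proves (iii).

To prove (i), put $\nu=g+g^2+\dots+g^\ell\in\End(M)$. In $K/N'$ we have $(gn)^\ell=\nu(n)g^\ell$. For
given $q$, the set of $n\in M$ for which this element fixes $q\bar\omega$ is empty or a coset of
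$\nu^{-1}(qM_0)$. If it contains more than half of $M$, then $\nu(M)\subseteq qM_0$. As $P\cap N$
maps onto $M$, \eqref{eq:stable} shows that
\begin{equation} \label{eq:norm}
(1+g^{-1}+\dots+g^{1-\ell})\,q\Lambda=0
\end{equation}
for a proportion of the $q\in F$ that tends to $1$.

Suppose that $y$ does not stabilize some $W\in\Sigma$. Then the components $g^jW$, $0\le j<\ell$, are
distinct. Take $\lambda\in\Lambda$ with projections $\lambda_j\in g^jW$ and $\lambda_0\ne0$. The
$F$-module $Y$ generated by $\lambda'=\sum_j\lambda_j$ is the direct sum of the modules $Y_j$
generated by the $\lambda_j$. Define a linear map $\theta:Y\to W$ to be $g^{-j}$ on $Y_j$. It is
injective on each $Y_j$, so $\dim\ker\theta\le(1-1/\ell)\dim Y$. Choose a basis of $Y$ inside the
orbit $F\lambda'$. Every translate of this basis by an element of $F$ has at most $\dim\ker\theta$
members in $\ker\theta$. Averaging over $F$, we find that $\theta(q\lambda')=0$ for at most a
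proportion $1-1/\ell$ of the $q\in F$. But \eqref{eq:norm}, projected to $W$, gives
$\theta(q\lambda')=0$. For large $i$ this is a contradiction, and (i) follows.

\smallskip
\emph{Step 4: conclusion.}
Discard the finitely many small $i$. The intersection $K_1$ of the stabilizers of the $\Sigma_i$ is
closed and contains $H$ and $y$. By the maximality of $H$ it is open. Let $K_2$ be the set of elements of
$K_1$ that, for every $i$, map into the Fitting subgroup of the group induced by $K_1$ on $F_i/F_i^0$.
This is a closed normal subgroup of $K_1$, and it contains $R$ by (iii). By
Lemma~\ref{lem:periodic}(b), applied to $R$, it is open.

So $U_i\le K_2$ for large $i$, and $\gamma_\infty(U_i)$ centralizes $F_i/F_i^0$. As it is normal in $K$,
it centralizes $F_i$ by (ii). If $T$ is nonabelian this is absurd, because $\gamma_\infty(U_i)$ covers
$M_i$. If $T$ is abelian, then $F_i$ contains its centralizer in $U_i/C_{U_i}(M_i)$, so
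$\gamma_\infty(U_i)$ acts on $M_i$ as a subgroup of $Z(F_i)$. Then $\gamma_\infty(\gamma_\infty(U_i))$
centralizes $M_i$, contrary to the choice of $M_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profinite}]
Suppose the theorem fails. By Lemmas~\ref{lem:zeroone} and \ref{lem:periodic}(d) there is a subgroup $H$ as
in Proposition~\ref{prop:visible}. Let $U$ be the subgroup provided there, and put $W_0=U$ and
$W_{j+1}=\gamma_\infty(W_j)$.

We claim that $W_3$ acts trivially on $\Omega$. If not, take a finite quotient of the $K$-space $\Omega$,
of least degree, on which $W_2$ induces a non-nilpotent group $W$. Let $\bar K$ be the group induced by
$K$, and put $A=\gamma_\infty(W)\ne1$. A minimal normal subgroup $Z\le A$ of $\bar K$ is a visible chief
factor $N/N'$ with $N\le U$. So it is a $p$-group for some $p$, and central in $W$. By minimality of the
degree, $A$ preserves each $Z$-orbit. Since it centralizes $Z$, it acts on each of these orbits as a
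subgroup of the regular abelian group induced by $Z$. So $A$ is an abelian $p$-group. The nilpotent group
$W/A$ acts on $A$ with $[A,W]=A$. Hence $O_{p'}(W/A)$ has no nontrivial fixed points on $A$, since its
fixed points form a direct summand on which $W$ acts as a $p$-group. This contradicts $Z\le A$, and proves the claim.

Take $R$ from Lemma~\ref{lem:periodic}(c), and put $R'=R\cap U$ and $V_j=R'W_j$. Then $V_0=U$ is open.
Suppose that $V_j$ is open. Almost every element of it has a positive power in $R'$, and
$\gamma_\infty(V_j)=\gamma_\infty(R')W_{j+1}\le V_{j+1}$. So $V_{j+1}$ is open by
Corollary~\ref{cor:pronil}. Thus $V_3\le H$ is open, a contradiction.
\end{proof}

\section{Finite Permutation Groups} \label{sec:perm}

Finite groups may have maximal subgroups of large index, and these disappear in a profinite limit. We
deal with them by Lemma~\ref{lem:layer}.

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
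If a permutation $g$ of degree $n$ has $cn$ cycles, then
\begin{equation} \label{eq:cycles}
\fix(g^m)\le mc\qquad\text{and}\qquad c\le\fix(g^{j!})+1/j
\end{equation}
for all $m,j\ge1$. Let $K$ be the free profinite group of rank $d$. Call a closed subgroup $H$
\emph{$(m,\eps)$-bad} if $\fix(g^m)\ge\eps$ on $K/H$ for all $g\in K$. By \eqref{eq:cycles} it suffices
to show that for all $m$ and $\eps>0$ there are only finitely many $(m,\eps)$-bad open subgroups.

This property passes to overgroups and to intersections of descending chains. So by
Theorem~\ref{thm:profinite} there is no infinite strictly descending chain of $(m,\eps)$-bad open
subgroups. Suppose there are infinitely many such subgroups. By K\"onig's lemma, some open subgroup $U$
has infinitely many $(m,\eps)$-bad maximal open subgroups $S_i$. Their indices tend to infinity. Let
$b=|K:U|$ and let $U_0$ be the core of $U$ in $K$.

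The set $K/S_i$ is a union of $b$ blocks, each permuted primitively by its stabilizer. For large $i$ the
group induced by $K$ has a minimal normal subgroup $N_i$ inside the image of $U_0$. It has no fixed points,
so it is transitive on every block. Its simple factors have bounded order by Lemma~\ref{lem:layer}(a). If
$g\in U_0$, then $g^m$ fixes a proportion at least $\eps$ of some block, and by Lemma~\ref{lem:layer}(c)
it has bounded order on that block. Let $S_i^0$ be the core of $S_i$ in $U$. We have shown that all these
$S_i^0$ are $(m',1/b)$-bad for a suitable $m'$.

Now apply K\"onig's lemma to composition series of the groups $U/S_i^0$. We obtain an open subgroup $U'$
with infinitely many $(m',1/b)$-bad open normal subgroups $S_i'$ such that $T_i=U'/S_i'$ is simple. Choose
$N_i$ as before, now for $K/S_i'$ and the core of $U'$. It induces $T_i$ on the block $U'/S_i'$, so it is a
direct power of $T_i$. Since $|T_i|\to\infty$, this contradicts Lemma~\ref{lem:layer}(a).
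\end{proof}

\section{Quasi-simple Groups} \label{sec:simple}

Let $k$ be an algebraically closed field of characteristic $p>0$. For $g\in\GL(V)$ let $e_V(g)$ be the
largest dimension of an eigenspace of $g$, divided by $\dim V$. This depends only on the image of $g$ in
$\PGL(V)$. A \emph{random weight} of a diagonalizable group on $V$ is a weight chosen with probability
proportional to its multiplicity.

\begin{lem} \label{lem:eigen}
Let $g\in\GL(V)$ and $j\ge1$.
\begin{enumerate}[\rm(a)]
\item Given a $g$-invariant filtration of $V$, $e_V(g)$ is at most the mean, weighted by dimension, of its
values on the factors. Also $e_{V\otimes V'}(g\otimes g')\le e_V(g)$.
\item Suppose $g$ permutes the summands of $V=\bigoplus V_i$, and those in cycles of length at most $j$ have
total dimension $\delta\dim V$. Then $e_V(g)\le\delta+1/j$.
\item $(e_V(g)\dim V)^2\le\dim C_{\End(V)}(g)$.
\item Let $A$ be a finite abelian $p'$-group acting on $V$, and $\chi,\chi'$ independent random weights. The mean of
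$e_V(a)^2$ over $A$ is at most $1/j+\operatorname{Prob}(\chi^{j!}=\chi'^{\,j!})$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part of (a) is clear, and the second follows by putting $g'$ in triangular form. For (b), an
eigenvector in the sum over a cycle is determined by one component. For (c), every linear map
$V/(g-\lambda)V\to\ker(g-\lambda)$ gives an endomorphism commuting with $g$. For (d), $e_V(a)^2$ is at most the
probability that $\chi(a)=\chi'(a)$, and a character of order $o$ is trivial on a proportion $1/o$ of $A$.
\end{proof}

We will need to treat several modules at once, and so we use random elements.

\begin{prop} \label{prop:simple}
For each $\eps>0$ there is an integer $D$, independent of $k$, such that every finite quasi-simple group $L$
carries a probability distribution for which the mean of $e_V(x)$ is at most $\eps$, for all irreducible
$kL$-modules $V$ with $\dim V\ge D$.
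\end{prop}

\begin{proof}
Finitely many simple groups $L/Z(L)$ can be disregarded by increasing $D$, and we may replace $L$ by its
universal cover.

\smallskip
\emph{Case 1: $L/Z(L)$ is alternating or classical, of degree or rank large in terms of $\eps$.}
Choose an odd prime $r$ and an integer $h$ with $2/r+2/h\le\eps$. We use the language of groups preserving a
nondegenerate form on a natural module $E$. For linear groups, orthogonal decompositions are to be read as
partitions of a fixed basis, and for alternating groups as partitions of the permutation domain.

For a nondegenerate subspace $X$ of large dimension, let $L(X)$ be the derived group of the preimage in $L$ of
the classical group on $X$. It is quasi-simple, and $L(X)$ and $L(X')$ commute when $X\perp X'$. If $X,X',X''$ are
mutually orthogonal and $X'$ is large, then
\begin{equation} \label{eq:generate}
\langle L(X+X'),L(X'+X'')\rangle=L(X+X'+X'').
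\end{equation}
This is clear for alternating groups. Otherwise, a hyperbolic pair (or basis vector) in $X'$ defines two opposite
parabolic subgroups. Their unipotent radicals generate the group, and each radical is generated by its
intersections with the two subgroups on the left.

Write $E=E_0\perp X$, where $\dim X$ is bounded in terms of $\eps$ and $E_0$ is an orthogonal sum of $r^h$ isometric
hyperbolic subspaces, which we call cells. Put $L_0=L(E_0)$. Choose mutually orthogonal copies $X_1,\dots,X_h$ of $X$ in
$E$. For $J\subseteq\{1,\dots,h\}$ let $f(J)$ be the dimension of the fixed space of $L((\sum_{i\in J}X_i)^\perp)$ on
$V$. If $J$ and $J'$ are disjoint, the corresponding two groups generate $L$ by \eqref{eq:generate}, and both contain
the group for $J\cup J'$. So $f(J\cup J')\ge f(J)+f(J')$. Each $L(X_i^\perp)$ is conjugate to $L_0$, and therefore
$$\dim C_V(L_0)\le(1/h)\dim V.$$

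Index the cells by $(\ZZ/r)^h$. For $J$ as above, let $Y_J$ be the product of the groups $L(X')$, where $X'$ runs over
the sums of the cells in the fibres of the projection to $(\ZZ/r)^J$. If $J$ and $J'$ are disjoint, then $Y_J$ and
$Y_{J'}$ generate $L_0$ and contain $Y_{J\cup J'}$. The perfect group $L_0$ has no nonzero fixed vector on $V/C_V(L_0)$.
Applying the same argument to this module, and writing $Y_i=Y_{\{i\}}$, we get
\begin{equation} \label{eq:mean}
\frac1h\sum_{i=1}^h\dim C_V(Y_i)\le\frac2h\dim V.
\end{equation}

Let $x_i\in L$ be a preimage of an element of order $r$ that permutes the cells by translating the $i$th coordinate.
Fix $i$ and put $x=x_i$. Then $x^r$ is central, and $Y_i=L_1\cdots L_r$ is a product of commuting quasi-simple groups
with $L_j^x=L_{j+1}$. Every finite nonabelian simple group is generated by two $p'$-elements \cite[Thm.~1.8]{GM2}, so
$L_1=\langle y_1,y_2\rangle$ for $p'$-elements $y_1,y_2$. For $t=1,2$, the conjugates of $y_t$ under $\langle x\rangle$
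generate an abelian $p'$-group, whose weight spaces are permuted by $x$ in orbits of length $1$ or $r$. The element
$z_t=y_t^{-1}y_t^x$ is trivial on those fixed by $x$. Hence any eigenspace of $x$ has a subspace of codimension at most
$(2/r)\dim V$ that is fixed by $z_1$ and $z_2$, and so by all their conjugates under $\langle x\rangle$.

The group generated by these conjugates induces all inner automorphisms on $L_2$, and it contains the noncentral element
$[z_1,z_2^x]$ of $L_2$. So it contains $L_2$, and hence $Y_i$. Thus
$$e_V(x_i)\le\dim C_V(Y_i)/\dim V+2/r.$$
By \eqref{eq:mean}, the uniform distribution on $x_1,\dots,x_h$ has the required property.

\smallskip
It remains to consider $L=\bG^F$, where $\bG$ is a simple simply connected algebraic group of bounded rank and $F$ is a
Steinberg endomorphism. Let $\bT$ be an $F$-stable maximal torus in an $F$-stable Borel subgroup, with character group
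$\mathcal X$. Then $F$ acts on $\mathcal X\otimes\mathbb R$ as $q$ times an isometry, and we may assume that $q$ is large.
The character group of $T=\bT^F$ is $\mathcal X/(F-1)\mathcal X$, and
\begin{equation} \label{eq:lang}
\|(F-1)\nu\|\ge(q-1)\|\nu\|\qquad\text{for }\nu\in\mathcal X.
\end{equation}
We take the uniform distribution on $T$. Fix $j$, large in terms of $\eps$, and put $m=j!$.

\smallskip
\emph{Case 2: $p$ is not the defining characteristic.}
By \eqref{eq:lang} each root has large order on $T$, so $x^m$ is regular for most $x\in T$. Let $O$ be the unipotent
radical of the Borel subgroup of $L$. For such $x$, the element $x^m$ acts coprimely and without nontrivial fixed points
on $O$, so it fixes no nontrivial irreducible character of $O$. By Lemma~\ref{lem:eigen}(b),
$e_V(x)\le\dim C_V(O)/\dim V+1/j$.

Let $\iota\in kO$ be the idempotent of the trivial module. If $C_V(O)=\iota V$ is nonzero, it is irreducible for
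$\iota\,kL\,\iota$, and so is generated by an eigenvector of $T$. By the Bruhat decomposition its dimension is at most the
order of the Weyl group. This settles Case 2.

\smallskip
\emph{Case 3: $p$ is the defining characteristic.}
By \cite[\S13]{St}, $V$ is the restriction of an irreducible $\bG$-module whose weights have norm $O(q)$. If two weights
satisfy $m(\chi-\chi')=(F-1)\nu$, then $\nu$ is bounded by \eqref{eq:lang}, so there are boundedly many possibilities for
$\chi-\chi'$. By Lemma~\ref{lem:eigen}(d) it suffices to show that all $\bT$-weight spaces have dimension $o(\dim V)$.

Suppose first that $V$ is $p$-restricted, and let $N$ be the number of positive roots. Then $V$ is generated from a highest
weight vector by the negative root vectors of the Lie algebra. The graded module for the Poincar\'e--Birkhoff--Witt
filtration is a $\bT$-equivariant quotient of a polynomial ring in $N$ variables. Its standard monomials, for any monomial
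order, form a basis that is closed under taking divisors. Among those of a given weight, none divides another. At most $s^N$
of them have all exponents less than $s$. If the $i$th exponent of one of them is at least $s$, lowering it gives $s$ further
basis monomials, and for fixed $i$ these sets are disjoint. So each weight space has dimension at most
$s^N+(N/s)\dim V$ for every $s\ge1$, as required.

In general $V$ is a tensor product of Frobenius twists of $p$-restricted modules. A random weight of $V$ is a sum of
independent random weights of the factors. If some factor has large dimension we are done. Otherwise there is a large number
$t$ of nontrivial factors, each of bounded dimension and with at least two weights. By the Kolmogorov--Rogozin inequality
\cite{Ro}, a sum of $t$ independent real random variables, none of which takes any value with probability greater than $1-c$,
takes each value with probability $O((ct)^{-1/2})$. Apply this after embedding $\mathcal X$ in $\mathbb R$.
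\end{proof}

\section{Linear Groups} \label{sec:linear}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G\le\GL(V)$ be irreducible and $d$-generated, with $e_V(g)>\eps$ for all $g\in G$. We must bound $\dim V$.
In this proof \emph{bounded} means bounded in terms of $d$ and $\eps$.

We first specialize, as in \cite[Thm.~5.8]{GM1}. The matrix entries of $G$ generate a finitely generated domain. By Burnside's
theorem $G$ contains a basis of $\End(V)$. Reduce modulo a maximal ideal that does not contain the determinant of this basis. The
image of $G$ is finite and absolutely irreducible, and the dimension of the largest eigenspace of an element does not decrease. So we may
assume that $G$ is finite and that the field $k$ is algebraically closed of characteristic $p>0$.

\smallskip
\emph{Step 1: Clifford theory.}
By Theorem~\ref{thm:perm}, \eqref{eq:cycles} and Lemma~\ref{lem:eigen}(b), the number of summands in any system of imprimitivity
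is at most some bounded $b$. In particular, every $N\trianglelefteq G$ has at most $b$ homogeneous components on $V$. Write one
of them as $U\otimes U'$, with $U$ irreducible for $N$. Its stabilizer $G_1$ acts by tensor products of operators, and so has an
image $\bar G_1$ in $\PGL(U)$. We claim:
\begin{equation} \label{eq:criterion}
\begin{gathered}
\text{if the elements $x\in\bar G_1$ with $e_U(x)>\eps/2$ have bounded order,}\\
\text{then $\dim U$ is bounded.}
\end{gathered}
\end{equation}
Let $o$ be the bound on the orders and $G_2$ the kernel of $G_1\to\bar G_1$. Then $|G:G_2|\ge(\dim U)^2$. If this is large,
Theorem~\ref{thm:perm} and \eqref{eq:cycles} give $g\in G$ such that $h=g^{b!}$ satisfies $\fix(h^{o!})<\eps/2$ on $G/G_2$. The
element $h$ stabilizes every homogeneous component. If it has order at most $o$ in the corresponding conjugate of $\bar G_1$, then
$h^{o!}$ fixes the corresponding fibre of $G/G_2\to G/G_1$ pointwise. So this happens for less than a proportion $\eps/2$ of the
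components. Lemma~\ref{lem:eigen}(a) now gives $e_V(h)\le\eps$, a contradiction.

\smallskip
\emph{Step 2: components.}
Let $E$ be the product of the components of $G$. Its irreducible constituents on $V$ are conjugate under $G$, and each is a tensor
product of irreducible modules for the components. Take $D$ from Proposition~\ref{prop:simple}. Every tensor factor has dimension
less than $D$. For otherwise each constituent has a factor of dimension at least $D$, and choosing independent random elements in
all components gives an element of $E$ for which the mean of $e_V$ is at most $\eps$.

Fix an integer $j>2/\eps^2$ and put $m=j!$. Let $E_1$ be the product of those components $L$ that have a $p'$-element $x_L$ with
$x_L^m\notin Z(L)$, and let $E_2$ be the product of the others. Both are normal in $G$. Suppose the constituents of $E_1$ have $t$
nontrivial tensor factors. The $x_L$ generate an abelian $p'$-group, and $x_L^m$ is not scalar on any nontrivial irreducible
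$kL$-module. So Lemma~\ref{lem:eigen}(a),(d) gives
$$\eps^2<1/j+(1-D^{-2})^t.$$
Thus $t$ is bounded, and the constituents of $E_1$ have bounded dimension.

A component in $E_2$ has a nontrivial irreducible representation of degree less than $D$, in which all eigenvalues are roots of
unity of bounded order. There are then boundedly many traces, and Burnside's trace argument shows that the component has bounded
order. Let $U=U_1\otimes\dots\otimes U_t$ be a constituent of $N=E_2$, where we list only the nontrivial factors. An element
$x\in\bar G_1$ permutes these factors, and is a tensor product over its cycles. On a cycle of length $\ell$ it has the form
$$u_1\otimes\dots\otimes u_\ell\longmapsto au_\ell\otimes u_1\otimes\dots\otimes u_{\ell-1}.$$
Choose a basis in which $a$ is triangular, and filter the tensor power by the sum of the indices of the basis vectors. On the graded
space the operator is monomial, and it shifts the words of length $\ell$ cyclically. The alphabet has at least two letters, so for large
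$\ell$ almost all words have $\ell$ distinct shifts. By Lemma~\ref{lem:eigen}(a),(b), the inequality $e_U(x)>\eps/2$ therefore bounds all
cycle lengths. A bounded power of $x$ then centralizes the images of all the components, and is trivial in $\PGL(U)$. By
\eqref{eq:criterion}, $\dim U$ is bounded. Hence the constituents of $E$ have bounded dimension.

\smallskip
\emph{Step 3: nilpotent normal subgroups.}
Let $A$ be a maximal abelian normal subgroup of $G$, $C=C_G(A)$ and $Q=F(C)$. By Step 1, $A$ is generated by $b$ elements and
$|G:C|\le b!$. Every abelian normal subgroup of $G$ contained in $C$ lies in $A$. So $Z(Q)=A$, and $Q$ has class at most $2$, since for
class $c\ge3$ the group $\gamma_{c-1}(Q)$ would be abelian and noncentral. Also $Q$ is a $p'$-group.

Let $U$ be a constituent of $N=Q$ and $\bar Q$ the image of $Q$ in $\PGL(U)$. This is an abelian group with a nondegenerate commutator
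pairing into $k^\times$, and representatives of its elements form a basis of $\End(U)$. An element of order $o$ in $\bar Q$ is represented by an operator that is
conjugate to its multiple by a primitive $o$th root of unity, so it has $e_U\le1/o$. If $\bar Q$ had large exponent, most of its elements
would have large order, and the mean of $e_V$ over $Q$ would be less than $\eps$. So $\bar Q$ has bounded exponent.

Let $x\in\bar G_1$ with $e_U(x)>\eps/2$. It acts monomially on our basis of $\End(U)$, so by Lemma~\ref{lem:eigen}(c) it has at least
$\eps^2|\bar Q|/4$ orbits on $\bar Q$. Hence a bounded power of $x$ centralizes a subgroup of bounded index in $\bar Q$. Since the exponent
is bounded, a bounded power centralizes $\bar Q$. The centralizer of $\bar Q$ in $\PGL(U)$ embeds in $\Hom(\bar Q,k^\times)$, so $x$ has
bounded order. By \eqref{eq:criterion}, $\dim U$ is bounded.

\smallskip
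\emph{Step 4: conclusion.}
The group $N=QE=F^*(C)$ is normal in $G$, and its constituents have bounded dimension. It remains to bound $|C:N|$. The group $Q/A$
embeds in a product of at most $b$ copies of $\bar Q$, so it has bounded order. So has $\Hom(Q/A,A)$, and hence also the image of $C$ in
$\Aut(Q)$. The number of components of $G$ is bounded by Steps 1 and 2. Thus a subgroup $C_1$ of bounded index in $C$ centralizes $Q$,
normalizes each component, stabilizes each homogeneous component of $V$ for $E$, and contains $E$.

For a component $L$, the almost simple group induced by $C_1$ on $L/Z(L)$ embeds in $\PGL(U)$, where $U$ is a nontrivial irreducible
$kL$-submodule of $V$, and $\dim U<D$. By Larsen and Pink \cite[Thm.~0.2]{LP}, a finite linear group of bounded degree has a normal subgroup
of bounded index that is an extension of a solvable group by a direct product of nonabelian simple groups. So $L/Z(L)$ has bounded index in this almost
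simple group. Hence a subgroup of bounded index in $C_1$ induces inner automorphisms on $E$. It lies in $E\,C_C(N)\le N$, and the proof is
complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char0}]
We may assume that the field is uncountable. The Zariski closure $\Gamma$ of $G$ is reductive, so $\Gamma^\circ$ has a dense subgroup with
two generators, and $\Gamma$ has one with $d+2$. By Theorem~\ref{thm:main}, the open set of elements of $\Gamma$ all of whose eigenspaces
have dimension at most $\eps\dim V$ is nonempty. In characteristic $0$ the semisimple elements contain a dense open subset of every
component of $\Gamma$. The intersection of these two open sets meets $G$.
\end{proof}

\section{Examples}

The direct powers mentioned in the introduction show that $n(d,\eps)$ must depend on $d$. The examples below concern other features of
our results.

\begin{example}
Let $B$ be a finite $d$-generator group of exponent $m$. The regular wreath product $C_2\wr B$ has $d+1$ generators, exponent dividing
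$2m$, and an irreducible complex representation of degree $|B|$. Every element has an eigenspace of dimension at least $|B|/(2m)$. So
$|B|\le n(d+1,1/(2m+1))$. Thus any proof of Theorem~\ref{thm:main} solves the restricted Burnside problem.
\end{example}

\begin{example}
In positive characteristic, the element in Theorem~\ref{thm:main} cannot always be chosen semisimple. Let $p$ be odd. The $2$-generator
group $C_2\wr C_{p^a}$ acts irreducibly in dimension $p^a$ over any field of characteristic $p$, and its semisimple elements have order
at most $2$.
\end{example}

\begin{example}
A uniformly random element need not have small eigenspaces. Let $r$ be an odd prime, and extend the extraspecial group of order $r^3$ and
exponent $r$ by an involution that inverts its central quotient. This $3$-generator group has a faithful irreducible complex representation of
degree $r$. Half of its elements have scalar square, and each of them has an eigenspace of dimension $(r+1)/2$. In the same spirit, the
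group $\ZZ_2\rtimes\{\pm1\}$ with $H=1$ shows that a set of positive measure is not enough in Theorem~\ref{thm:prop}.
\end{example}

\end{document}
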